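\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

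\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title{On the number of exceptional primes of an elliptic curve over $\QQ$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\QQ$ be an elliptic curve without complex multiplication. A prime $\ell$ is exceptional for $E$ if the Galois representation on the $\ell$-torsion of $E$ is not surjective. Conjecturally no prime $\ell>37$ is exceptional. We prove that every such curve has fewer than $2000$ exceptional primes $\ell\equiv 1\pmod 4$. The main step is an effective form of Mordell's conjecture for the modular curves $X_{ns}^+(N)$, where $N$ is a product of $100$ distinct primes $\ell\equiv 1 \pmod 4$ larger than $10^4$: the $j$-invariant of a rational point has logarithmic height at most $N^{10}$.
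\end{abstract}

\maketitle

\section{Exceptional primes}\label{S:intro}

Let $E$ be a non-CM elliptic curve over $\QQ$. The action of $\Gal_\QQ:=\Gal(\Qbar/\QQ)$ on the points of order dividing a prime $\ell$ gives a representation
\[
\rho_{E,\ell}\colon \Gal_\QQ\to\GL_2(\FF_\ell).
\]
We call $\ell$ \textsf{exceptional} for $E$ if $\rho_{E,\ell}$ is not surjective. Serre \cite{Ser72} proved that $E$ has only finitely many exceptional primes.

Zywina \cite{Zyw15} listed the known exceptional pairs $(E,\ell)$, together with their images, and conjectured that the list is complete. It contains no prime $\ell>37$. By theorems of Mazur, Serre and Bilu--Parent--Rebolledo, the image at an exceptional prime $\ell>37$ lies in the normalizer of a non-split Cartan subgroup, see \cite[Theorem 1.11]{Zyw15}. The list has since been shown to be complete for $\ell=13$ and $\ell=17$ \cite{BDMTV19,BDMTV23}, and the image at an exceptional $\ell>37$ is now known to be the whole normalizer \cite{LFL21,FL}.

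These results do not limit how many primes can be missing from the list for a given curve. Isogeny estimates bound the product of the exceptional primes in terms of the height of $E$ \cite{LF16,Fur}, and the resulting bound for their number grows with the height. For half of the primes, we give a bound that does not depend on $E$.

\begin{thm}\label{T:main}
Let $E$ be a non-CM elliptic curve over $\QQ$. There are fewer than $2000$ primes $\ell\equiv 1\pmod 4$ for which $\rho_{E,\ell}$ is not surjective.
\end{thm}

The theorem follows by comparing an isogeny estimate with the upper bound below. Here $h$ is the absolute logarithmic Weil height and $j_E$ is the $j$-invariant of $E$.

\begin{thm}\label{T:height}
Let $N$ be a product of $100$ distinct primes, each larger than $10^4$ and congruent to $1$ modulo $4$. Let $E/\QQ$ be a non-CM elliptic curve for which every prime dividing $N$ is exceptional. Then
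\[
h(j_E)\le N^{10}.
\]
\end{thm}

In particular, the rational points of $X_{ns}^+(N)$ can in principle be computed for all such $N$. No assumption is made on the denominator of $j_E$ or on the reduction of $E$.

\begin{remark}
We do not prove Zywina's conjecture. Theorem~\ref{T:main} bounds the number of exceptional primes and not their size, and our argument does not apply to the primes $\ell\equiv 3\pmod 4$, see Remark~\ref{R:3mod4}. Turcas \cite[\S1.4]{Tur} reports an announcement by Alp\"oge, so far without proofs, that $\rho_{E,\ell}$ is surjective for all $\ell>2^{2^{161}}$. We make no use of that statement, and it does not give the numerical bounds above.
\end{remark}

\noindent\textit{Notation.} As in \cite{Zyw15}, we denote by $B(\ell)$, $C_s(\ell)$ and $C_{ns}(\ell)$ a Borel, a split Cartan and a non-split Cartan subgroup of $\GL_2(\FF_\ell)$, and by $N_s(\ell)$ and $N_{ns}(\ell)$ the normalizers of the last two. Absolute values on a number field $F$ extend the usual ones on $\QQ$, and we set $n_v=[F_v:\QQ_v]/[F:\QQ]$. Heights and arithmetic intersection numbers are normalized to be independent of $F$.

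\subsection{Overview}
In \S\ref{S:characters}, we show that the large exceptional primes $\ell\equiv 1\pmod 4$ all give the same quadratic character. So the curve $E$ of Theorem~\ref{T:height} gives a point $P$ on $X_{ns}(N)$ that is rational up to a single involution, although a group $W$ of order $2^{100}$ acts on this curve. In \S\ref{S:modular}, we compare $P$ with a CM point $Q$ on $X_0(N^2)$. By Kolyvagin's method, the two points are proportional in many Hecke eigenspaces. This rank one part of the Jacobian was used by Dogra and Le Fourn \cite{DLF21} for quadratic Chabauty.

We then apply the method of Vojta's proof of Mordell's conjecture \cite{Voj91} to the pair $(P,Q)$. That method is usually ineffective because it needs two points of large height. Here $Q$ is known, and it serves as an anchor in the sense of Bombieri's effective Thue--Siegel principle \cite{Bom82}. The height of $Q$ is only of order $\log N$, but so are the error terms. These estimates occupy \S\S\ref{S:heights}--\ref{S:cusps}. The constant factor that is lost is recovered by applying Dyson's lemma at all $2^{100}$ translates of $(P,Q)$ under $W$. The versions of Dyson's and Siegel's lemmas that we need are proved in \S\ref{S:product}. The two theorems are proved in \S\ref{S:proof height} and \S\ref{S:proof main}.

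\section{Quadratic characters}\label{S:characters}

Let $\ell>37$ be exceptional for a non-CM curve $E/\QQ$. After conjugating, $\rho_{E,\ell}$ takes values in $N_{ns}(\ell)$. We obtain a character
\[
\varepsilon_\ell\colon\Gal_\QQ\to N_{ns}(\ell)/C_{ns}(\ell)\cong\{\pm1\}.
\]
It was introduced by Serre \cite{Ser72}, and its ramification is studied in \cite{Zyw22}.

\begin{prop}\label{P:characters}
If $\ell,\ell'>37$ are exceptional for $E$ and $\ell\equiv\ell'\equiv1\pmod 4$, then $\varepsilon_\ell=\varepsilon_{\ell'}$.
\end{prop}
\begin{proof}
Every element of $N_{ns}(\ell)-C_{ns}(\ell)$ has trace $0$. The group $C_{ns}(\ell)\cap\SL_2(\FF_\ell)$ has order $\ell+1\equiv 2\pmod 4$. So it has no element of order $4$, and hence none of trace $0$. Therefore an element of $N_{ns}(\ell)\cap\SL_2(\FF_\ell)$ lies outside $C_{ns}(\ell)$ if and only if its trace is $0$.

Let $\sigma$ lie in an inertia group at a prime $p$. For $\ell\ne p$, it acts on the $\ell$-adic Tate module with determinant $1$, and its trace is an integer $a(\sigma)\in[-2,2]$ independent of $\ell$. This follows from \cite{ST68} if $E$ has potentially good reduction at $p$, and from the Tate curve otherwise. So $\varepsilon_\ell(\sigma)=-1$ if and only if $a(\sigma)=0$. In particular, $\varepsilon_\ell\varepsilon_{\ell'}$ is unramified at all $p\nmid\ell\ell'$.

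Now take $p=\ell\ne\ell'$. It is shown in \cite[\S8]{Zyw15} that $E$ has potentially good reduction at $\ell$, that inertia acts irreducibly on $E[\ell]$ over a field of good reduction, and that inertia at $\ell$ maps into $C_{ns}(\ell)$. (This is done there after a quadratic twist, which affects neither character.) So $\varepsilon_\ell$ is unramified at $\ell$ and the reduction is supersingular. If $a(\sigma)=0$, then $\sigma$ induces an automorphism of order $4$ of the reduction, which therefore has $j$-invariant $1728$. This is impossible, since that curve is ordinary when $\ell\equiv1\pmod4$. So $\varepsilon_{\ell'}$ is also unramified at $\ell$.

By symmetry, $\varepsilon_\ell\varepsilon_{\ell'}$ is unramified at every prime. It is thus trivial.
\end{proof}

\begin{remark}\label{R:3mod4}
When $\ell\equiv3\pmod4$, both cosets of $C_{ns}(\ell)$ contain elements of determinant $1$ and order $4$. The ramification of $\varepsilon_\ell$ is then no longer determined by the integers $a(\sigma)$.
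\end{remark}

\section{Modular curves}\label{S:modular}

Until the end of \S\ref{S:proof height}, fix $N$ and $E$ as in Theorem~\ref{T:height}. The letter $\ell$ will denote a prime dividing $N$. Set
\[
h:=h(j_E)\qquad\text{and}\qquad \Lambda:=\log N>921.
\]

\subsection{Two curves}
A subgroup $G$ of $\GL_2(\ZZ/N\ZZ)$ that contains $-I$ and has surjective determinant gives a modular curve $Z=X_G$ over $\QQ$ with a morphism $j\colon Z\to\PP^1$. Let $J_Z$ be its Jacobian. The space $V_Z:=J_Z(\Qbar)\otimes\RR$ carries the N\'eron--Tate pairing $\ang{\ ,\ }$, normalized so that $|x|^2=\ang{x,x}$ is the height attached to twice the theta divisor. Differences of cusps vanish in $V_Z$ by the Manin--Drinfeld theorem. For $x\in Z(\Qbar)$, we also write $x$ for the class in $V_Z$ of $x$ minus a cusp.

For a homomorphism $t$ of Jacobians with real coefficients, let $t^\dagger$ be its dual. It is the adjoint of $t$ for the N\'eron--Tate pairings. Traces and operator norms will refer to the action on holomorphic differentials with their $L^2$-norm.

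Let $X$ and $Y$ be the modular curves of the groups $\prod_\ell C_{ns}(\ell)$ and $\prod_\ell C_s(\ell)$. Their degrees over the $j$-line are $d:=\prod\ell(\ell-1)$ and $d_Y:=\prod\ell(\ell+1)$. All their cusps have width $N$, and they have at most $2^{100}$ elliptic points of each order. By the genus formula, their genera $g$ and $g_Y$ satisfy
\begin{equation}\label{E:genus}
0.99N^2\le d\le N^2\le d_Y\le 2N^2,\qquad d/13\le g\le d/12,\qquad g_Y\le N^2/6.
\end{equation}
The group $W:=\prod_\ell\{\pm1\}$ acts on $X$ and $Y$ over $\QQ$ through the normalizers of the Cartan subgroups. It acts freely on the fibers over $j\neq0,1728,\infty$. Set $w:=(-1,\dots,-1)\in W$. We have $Y\cong X_0(N^2)$ by \cite[Lemma 3.6]{Zyw15}, and $w$ corresponds to the Fricke involution.

\subsection{Newforms}
The letter $f$ will run over the normalized newforms of weight $2$ for $\Gamma_0(N^2)$. None of them has complex multiplication, since no imaginary quadratic field is unramified outside $N$. Let $e_f\in\End(J_Y)\otimes\RR$ be the Hecke idempotent of $f$. It is self-adjoint, has trace $1$ and commutes with $W$.

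\begin{lemma}\label{L:chen}
There are elements $\varphi_f\in\Hom_\QQ(J_Y,J_X)\otimes\RR$, commuting with $W$, such that $\varphi_f^\dagger\varphi_f=e_f$ and $\varphi_f^\dagger\varphi_{f'}=0$ for $f\neq f'$. The real vectors $(t_f)$ for which $\sum t_f\varphi_f$ lies in $\Hom_\QQ(J_Y,J_X)\otimes\QQ$ are dense.
\end{lemma}
\begin{proof}
This is Chen's isogeny. With $G=\GL_2(\FF_\ell)$, we have by \cite{Che98,dSE00} isomorphisms of $G$-modules
\[
\QQ[G/C_s]\oplus\QQ^2\cong\QQ[G/C_{ns}]\oplus\QQ[G/B]^2,\qquad
\QQ[G/N_s]\oplus\QQ\cong\QQ[G/N_{ns}]\oplus\QQ[G/B].
\]
So after removing the trivial and Steinberg components, $\QQ[G/C_s]$ and $\QQ[G/C_{ns}]$ are isomorphic as modules over $G\times\{\pm1\}$. Take the tensor product over $\ell\mid N$ and apply it to the Jacobian of the $\QQ$-curve $X(N)$. The removed components give the old part of $J_Y$. We obtain a $W$-equivariant element $u$ of $\Hom_\QQ(J_Y,J_X)\otimes\QQ$ that vanishes on the old part and has finite kernel on the new part.

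The algebra of $\QQ$-endomorphisms of the new part is the Hecke algebra \cite{Rib80}. Hence $u^\dagger u=\sum c_fe_f$ with $c_f>0$, and we set $\varphi_f:=c_f^{-1/2}ue_f$. The last assertion holds since the rational Hecke algebra is dense in $\bigoplus\RR e_f$.
\end{proof}

Replacing the factor $C_s(\ell)$ by either of the two Borel subgroups that contain it gives morphisms $\pi_\ell$ and $\pi_\ell'$ of degree $\ell$ from $Y$ to other modular curves.

\begin{lemma}\label{L:old}
For $y\in V_Y$, we have $\big|y-\sum_fe_fy\big|^2\le\sum_{\ell}\frac2\ell\big(|\pi_\ell y|^2+|\pi_\ell'y|^2\big)$.
\end{lemma}
\begin{proof}
Let $p$ and $p'$ be the orthogonal projections given by averaging over the two Borel subgroups at $\ell$. We have $|py|^2=|\pi_\ell y|^2/\ell$, and similarly for $p'$. On the trivial representation of $\GL_2(\FF_\ell)$ both projections are the identity. On the Steinberg representation they project onto two lines whose angle has cosine $1/\ell$. They vanish on the other irreducible representations. So the projection onto the $\ell$-old subspace, which is the sum of their images, is at most $2(p+p')$. These projections commute as $\ell$ varies, and the lemma follows by summing over $\ell$.
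\end{proof}

\subsection{Two points}
The curve $E$ gives a point $P\in X(\Qbar)$ with $j(P)=j_E$, on which $\sigma\in\Gal_\QQ$ acts as the element $(\varepsilon_\ell(\sigma))_\ell$ of $W$. By Proposition~\ref{P:characters},
\begin{equation}\label{E:galois P}
\sigma P\in\{P,wP\}\qquad\text{for all }\sigma\in\Gal_\QQ.
\end{equation}

Let $K=\QQ(i)$ and $\OO=\ZZ[2i]$. The order $\OO$ has class number $1$. Let $A/\QQ$ be an elliptic curve with complex multiplication by $\OO$. Its $j$-invariant $j_0$ satisfies
\[
j_0=2^33^311^3\qquad\text{and}\qquad j_0-1728=2^33^67^2.
\]
Every $\ell\mid N$ splits in $K$, so there is an ideal $\mathfrak n$ with $\OO/\mathfrak n\cong\ZZ/N\ZZ$. The triple $(A,A[\mathfrak n],A[\bar{\mathfrak n}])$ defines a point $Q\in Y(K)$.

\begin{prop}\label{P:rank one}
If $we_f=e_f$ and $e_fQ\ne0$, then $\varphi_f^\dagger P$ is a real multiple of $e_fQ$.
\end{prop}
\begin{proof}
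We use the theorem of Kolyvagin and Logach\"ev in the form proved by Nekov\'a\v r \cite{Nek07}. Let $A_f$ be the simple factor of $J_Y$ attached to $f$, which has no complex multiplication. The theorem says that if the trace to $K$ of a point with CM by $K$ has infinite order in $A_f$, then $A_f(K)\otimes\QQ$ has dimension $1$ over the Hecke field of $f$. Applied to $Q$, it shows that $e_f(J_Y(K)\otimes\RR)=\RR\cdot e_fQ$.

We have $\varphi_f^\dagger w=\varphi_f^\dagger$. So $\varphi_f^\dagger P$ is fixed by $\Gal_\QQ$ by (\ref{E:galois P}), and hence lies in $e_f(J_Y(\QQ)\otimes\RR)$.
\end{proof}

\section{Heights}\label{S:heights}

\subsection{Adelic line bundles}\label{SS:adelic}
We use integrable adelic line bundles with real coefficients, written additively, see \cite{Zha95,YZ}. Intersection numbers of nef bundles are non-negative. On a curve, for a non-zero rational section $s$ of $\cL'$, we have \cite{CT09}
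\begin{equation}\label{E:induction}
\cL\cdot\cL'=h_\cL(\operatorname{div}s)-\sum_vn_v\int\log\|s\|_v\,c_1(\cL)_v.
\end{equation}
If $\cL$ has degree $0$ and class $x\in V_Z$, then the Hodge index theorem of Faltings and Hriljac says that
\begin{equation}\label{E:hodge}
\cL^2\le-|x|^2,
\end{equation}
with equality when all the measures $c_1(\cL)_v$ vanish.

On a modular curve $Z$, let $\cH$ be the pullback by $j$ of $\OO(1)$ with its Weil metrics. It is nef, its height function is $h\circ j$, and $\cH^2=0$. For a self-adjoint $u\in\End_\QQ(J_Z)\otimes\RR$, let $\Theta_u$ be the pullback to $Z$ of the canonically metrized symmetric bundle on $J_Z$ with height function $\ang{x,ux}$. It has degree $2\tr u$, and it is nef if $u\ge0$. Suppose that $u$ has orthonormal eigenvectors $\omega_i$ with eigenvalues $u_i$. Then the curvature of $\Theta_u$ on $Z(\CC)$ is $2\sum u_i\mu_{\omega_i}$, where $\mu_\omega$ is the probability measure $\frac{\sqrt{-1}}2\,\omega\wedge\bar\omega$.

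At a finite place, Raynaud's uniformization \cite{BL91} shows that an analytic map from an open polydisc to an abelian variety lands, after a translation, in the kernel of reduction of the semi-abelian model. Therefore:
\begin{equation}\label{E:trivial}
\text{\emph{at a finite place, a canonical metric pulls back to a trivial metric on an open polydisc.}}
\end{equation}

\begin{lemma}\label{L:theta H}
Let $Z$ be $X$ or $Y$, and let $u\ge0$. Then
\[
\Theta_u\cdot\cH=2\sum_iu_i\int_{Z(\CC)}\log^+|j|\,\mu_{\omega_i}\le 2N\tr u
\qquad\text{and}\qquad
\Theta_u^2\le\frac{4\tr u}{\deg j}\,\Theta_u\cdot\cH.
\]
\end{lemma}
\begin{proof}
Apply (\ref{E:induction}) to the section of $\cH$ with divisor $j^*(\infty)$. The cusps have $\Theta_u$-height $0$. At a finite place, the Tate curve shows that the locus $|j|_v>1$ is a disjoint union of open discs, so it carries no curvature by (\ref{E:trivial}). This gives the formula.

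On the standard fundamental domain of $\SL_2(\ZZ)$, with $y=\im\tau$, we have $|j|\le e^{2\pi y}+2100$ and hence
\begin{equation}\label{E:log j}
\log^+|j|\le 9.1\,y.
\end{equation}
On $y>1$, the distribution of $y$ under $\mu_\omega$ has a density $\sum_{n\ge1}c_ne^{-4\pi ny/N}$ with $c_n\ge0$. So $\int y\,\mu_\omega\le1+N/4\pi$, which gives the first inequality. The second is (\ref{E:hodge}) for $\Theta_u-(2\tr u/\deg j)\cH$.
\end{proof}

\subsection{Discs}
Let $x\in Z(F)$ be a point over a number field with $j(x)\ne0,1728,\infty$. Set
\[
\rho_v:=\min\{|j(x)|_v,\,|j(x)-1728|_v\}.
\]
The map $j$ is \'etale over the open disc of radius $\rho_v$ about $j(x)$. A \textsf{system of discs} at $x$ consists of radii $r_v$ such that $j$ has an analytic section through $x$ on the open disc of radius $r_v$ about $j(x)$. We require that $r_v=\rho_v/2$ at the infinite places, and that $r_v\le\rho_v$ at the finite places with equality for almost all $v$. Let $\Delta_{x,v}$ be the image of the section, and define
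\[
c(x):=-\sum_vn_v\log r_v.
\]

\begin{lemma}\label{L:discs}
There are systems of discs with the following properties.
\begin{enumerate}
\item[(i)] If $Z=X$ and $j(x)=j_E$, then $c(x)\le h+N^3$.
\item[(ii)] If $Z=X_G$ is arbitrary and $j(x)=j_0$, then $c(x)\le\frac32\Lambda+40$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the product formula,
\[
-\sum n_v\log\rho_v=\sum n_v\log\max\{|j(x)|_v,|j(x)-1728|_v\}\le h(j(x))+\log1729.
\]
We use a theorem of Dwork and Robba \cite{DR79}: an \'etale cover of degree $n$ of an open $p$-adic disc of radius $\rho$ splits over the concentric open disc of radius $\rho/(np^{1/(p-1)})$, and it splits over the whole disc if $p>n$. In (i), we can thus take $r_v=\rho_v/2d$ at the places over $p\le d$ and $r_v=\rho_v$ at the other finite places.

For (ii), it suffices to find sections of $X(N)$. If $v\nmid2\cdot3\cdot7\cdot11\cdot N$, then the integral model of $X(N)$ is finite \'etale over the residue class of $j_0$, and we take $r_v=1$.

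If $v\mid2\cdot3\cdot7\cdot11$, choose $m\in\{3,4\}$ prime to $v$. The curve $X(m)$ has geometric degree at most $24$, so it has a section on the disc of radius $r_v=\rho_v/48$. This section lands in a non-cuspidal residue class, over which $X(mN)\to X(m)$ splits.

If $v\mid\ell$ with $\ell\mid N$, then $A$ has ordinary reduction with $j$-invariant different from $0$ and $1728$. The residue class of $j_0$ is the open unit disc in the coordinate $q-1$, where $q$ is the Serre--Tate parameter, and $A$ corresponds to $q=1$. The $N$-torsion is trivialized wherever $q^{1/\ell}$ is analytic, so we can take $r_v=\ell^{-3/2}$.

Altogether, $c(x)\le\log j_0+\log1729+\log2+4\log48+\frac32\Lambda$.
\end{proof}

We fix these systems of discs from now on.

\begin{lemma}\label{L:heights}
\begin{enumerate}
\item[(i)] A point $x$ on any $X_G$ with $j(x)=j_0$ satisfies $c(x)\le2\Lambda$ and $|x|^2\le2\Lambda$.
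\item[(ii)] Suppose that $h>N^{10}$. A point $x$ on $X$ with $j(x)=j_E$ satisfies $c(x)\le2h$ and $|x|^2\le2h$. Moreover, $|\varphi_f^\dagger x|^2\ge h/d$ for every $f$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\hat x$ be the divisor $x$ with the Green function that equals $\log(r_v/|j-j(x)|_v)$ on $\Delta_{x,v}$ and vanishes elsewhere. Its curvature is supported on the boundaries of the discs, so (\ref{E:induction}) gives $\hat x^2=-c(x)$. It also gives
\begin{equation}\label{E:xhat}
0\le\hat x\cdot\cH-h(j(x))\le1\qquad\text{and}\qquad0\le\hat x\cdot\Theta_e-|ex|^2\le1
\end{equation}
for a self-adjoint idempotent $e$ of trace $1$. Indeed, at the finite places neither bundle has curvature on $\Delta_{x,v}$. At an infinite place, $\log^+|j|$ differs from its value at $x$ by at most $\log2$ on $\Delta_{x,v}$. The section of $j$ extends to the disc of radius $2r_v$, so by the mean value inequality $\mu_\omega$ has density at most $1/(\pi r_v^2)$ on $\Delta_{x,v}$. This proves (\ref{E:xhat}).

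Set $\cL:=\hat x-\cH/\deg j$. By (\ref{E:hodge}) and (\ref{E:xhat}),
\[
|x|^2\le-\cL^2\le c(x)+2(h(j(x))+1)/\deg j.
\]
With Lemma~\ref{L:discs}, this proves (i) and the upper bounds in (ii). In case (ii) it also shows that $-\cL^2\le2h$.

Now take $e=\varphi_f\varphi_f^\dagger$, so that $|ex|=|\varphi_f^\dagger x|$, and set $\cL':=\Theta_e-2\cH/d$. Lemma~\ref{L:theta H} gives $-\cL'^2\le8N/d\le1/2$. By (\ref{E:hodge}) we may apply the Cauchy--Schwarz inequality, so $|\cL\cdot\cL'|\le\sqrt h$. Expanding $\cL\cdot\cL'$ and using (\ref{E:xhat}), we find that
\[
|ex|^2\ge2h/d-1-\sqrt h\ge h/d.\qedhere
\]
\end{proof}

\section{The height of the CM point}\label{S:CM}

\begin{prop}\label{P:CM}
We have $\sum_f|e_fQ|^2\ge\Lambda/5$, where the sum is over the $f$ with $we_f=e_f$.
\end{prop}

We will show that
\begin{equation}\label{E:D height}
|Q+wQ|^2\ge2\Lambda-740.
\end{equation}
This suffices. By Lemmas~\ref{L:old} and \ref{L:heights}(i), the old part of $Q$ has squared norm at most $\sum_\ell8\Lambda/\ell\le0.08\Lambda$. So the sum in the proposition is at least $\Lambda/2-185-0.08\Lambda\ge\Lambda/5$.

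The proof of (\ref{E:D height}) is a simple case of the local computations of Gross and Zagier \cite{GZ86}. See \cite{MU98} for related estimates at squarefree level.

\subsection{Local decomposition}
Identify $Y$ with $X_0(N^2)$, and let $j_1=j(\tau)$ and $j_2=j(N^2\tau)$. These functions are exchanged by $w$. The point $Q$ corresponds to a cyclic isogeny $A/A[\bar{\mathfrak n}]\to A/A[\mathfrak n]$, so $j_1(Q)=j_2(Q)=j_0$. Write
\[
D:=(Q)+(wQ)-(\infty)-(0)=\sum m_x(x),
\]
and choose the local parameters $z_Q=z_{wQ}=j_1-j_0$, $z_\infty=1/j_1$ and $z_0=1/j_2$.

Consider the model of $X_0(N^2)$ over $\ZZ[i]$ from \cite{KM85}, see also \cite[\S III.1]{GZ86}. It is smooth with irreducible fibers away from $N$. Let $v$ be a place over $\ell\mid N$. The ordinary points for which the $\ell$-part of the kernel is multiplicative are smooth points of the component containing $\infty$. Those for which it is \'etale are smooth points of the component containing $0$. One of $Q$ and $wQ$ is of each kind. So on a desingularization of the model, the closure of $D$ has degree $0$ on every component of every fiber.

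Let $G$ be a harmonic function on $Y(\CC)-\operatorname{supp}D$ with $G=m_x\log|z_x|+c_x+o(1)$ near each $x$. The closure of $D$, with the Green function $-G$, has zero curvature at all places. Let $\delta_{x,v}$ be the valuation of $dz_x$ in the cotangent module of the section $x$. The cusps $0$ and $\infty$ do not meet each other, nor do they meet $Q$ or $wQ$. The case of equality in (\ref{E:hodge}) thus gives
\begin{equation}\label{E:local}
|Q+wQ|^2=\sum_xm_xc_x+\frac12\sum_{v\text{ finite}}\Big(\sum_x\delta_{x,v}-2(Q\cdot wQ)_v\Big)\log\mathrm Nv.
\end{equation}

\subsection{The finite places}
Each $z_x$ is regular along the section $x$, so $\delta_{x,v}\ge0$. The function $j_1-j_0$ vanishes on both $Q$ and $wQ$, so $\delta_{Q,v}$ and $\delta_{wQ,v}$ are at least $(Q\cdot wQ)_v$. Every finite place therefore contributes a non-negative amount to (\ref{E:local}).

Let $\tau_0$ represent $Q$. We have $N^2\tau_0=\gamma\tau_0$ for some $\gamma\in\SL_2(\ZZ)$. The primitive matrix $\gamma^{-1}\operatorname{diag}(N^2,1)$ fixes $\tau_0$. It corresponds to an element $\nu\in\OO$ of norm $N^2$ that is not divisible by any $\ell$, and its derivative at $\tau_0$ is $\bar\nu/\nu$. So $dj_1/dj_2$ takes the value $\nu/\bar\nu$ at $Q$ and the value $\bar\nu/\nu$ at $wQ$. At a place $v\mid N$, one of these two numbers has valuation $2$. Since $dj_2$ is integral along both sections, we obtain $\delta_{Q,v}+\delta_{wQ,v}\ge2$. We also have $(Q\cdot wQ)_v=0$. There are two places over each $\ell$, so the finite places contribute at least $2\Lambda$.

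\subsection{The infinite place}
Let $\Delta_Q$ be the disc $|\zeta_Q|<1$, where $\zeta_Q=10(\tau-\tau_0)/(\tau-\bar\tau_0)$. Let $\Delta_\infty$ be the disc $|\zeta_\infty|<1$, where $\zeta_\infty=e^{6\pi}e^{2\pi i\tau}$. Define $\Delta_x$ and $\zeta_x$ for $x=wQ$ and $x=0$ by applying $w$.

The point $\tau_0$ is $\SL_2(\ZZ)$-equivalent to $2i$. The corresponding disc about $2i$ lies inside the standard fundamental domain and below the line $\im\tau=3$. It follows that the four discs are embedded in $Y(\CC)$ and disjoint. Their hyperbolic areas are $4\pi/99>1/8$ at the CM points and $1/3$ at the cusps. The number $s_x:=|dz_x/d\zeta_x|(x)$ equals $0.4\,|j'(2i)|<10^6$ at the CM points and $e^{-6\pi}<10^{-6}$ at the cusps. So $\sum\log s_x<0$.

Let $G'$ be obtained from $G$ by subtracting $m_x\log|\zeta_x|$ on each $\Delta_x$. It is continuous, it is harmonic off the boundary circles, and $G'(x)=c_x+m_x\log s_x$. Let $\phi$ be the function equal to $m_x/\operatorname{area}(\Delta_x)$ on each $\Delta_x$ and to $0$ elsewhere. For the hyperbolic measure, $\phi$ has mean $0$ and $\|\phi\|_2^2\le22$. By Green's formula and the mean value property, the Dirichlet integral $I$ of $G'$ satisfies
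\[
\frac I{2\pi}=-\sum_xm_xG'(x)=-\int G'\phi.
\]
Selberg's bound $\lambda_1\ge3/16$ \cite{Sel65} shows that the right side is at most $(22\cdot\frac{16}3I)^{1/2}$. Hence $I/2\pi\le2\pi\cdot22\cdot\frac{16}{3}<740$, and
\[
\sum m_xc_x=-I/2\pi-\sum\log s_x\ge-740.
\]
This proves (\ref{E:D height}) and Proposition~\ref{P:CM}.

\section{Newforms near the cusps}\label{S:cusps}

For newforms on $Y$, we need a much better bound than that of Lemma~\ref{L:theta H}.

\begin{prop}\label{P:cusps}
We have $\Theta_{e_f}\cdot\cH\le3000\Lambda$ for every $f$.
\end{prop}

Set $\delta:=1/(32\Lambda)$ and $L(s):=L(s,\Sym^2f)$, normalized to have center $1/2$. The next lemma uses the auxiliary function of Goldfeld, Hoffstein and Lieman \cite{GHL94}.

\begin{lemma}\label{L:GHL}
We have $L(1+\delta)\le4e^{3\delta}L(1)$.
\end{lemma}
\begin{proof}
Since $f$ has no complex multiplication, the completed $L$-functions of $\Sym^2f$ and $\Sym^4f$ are entire and satisfy the usual functional equations, see \cite{NT21}. Their gamma factors are $\Gamma_\RR(s+1)\Gamma_\CC(s+1)$ and $\Gamma_\RR(s)\Gamma_\CC(s+1)\Gamma_\CC(s+2)$. At each $\ell$, the form $f$ has conductor $\ell^2$ and trivial central character, so it is tamely ramified. The two conductors are thus at most $N^3$ and $N^5$.

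The Rankin--Selberg square of $1\boxplus\Sym^2f$ is
\[
D(s)=\zeta(s)^2L(s)^3L(s,\Sym^4f).
\]
It has conductor at most $N^{14}$, and $-D'/D$ has non-negative coefficients \cite[Lemma a]{HR95}. Its gamma factors all have negative logarithmic derivative at $1+\delta$. The Hadamard factorization \cite[Theorem 5.6]{IK04} now gives
\[
3\sum_\rho\re\frac1{1+\delta-\rho}\le\frac2\delta+2+7\Lambda\le\frac9{4\delta},
\]
where $\rho$ runs over the non-trivial zeros of $L$. So the numbers $z_\rho:=\delta/(1+\delta-\rho)$ have positive real parts with sum at most $3/4$. The completion $\xi$ of $L$ therefore satisfies
\[
\frac{\xi(1)}{\xi(1+\delta)}=\prod_\rho|1-z_\rho|\ge1-\sum_\rho\re z_\rho\ge\frac14.
\]
The gamma factor of $L$ has logarithmic derivative at least $-3$ on $[1,1+\delta]$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:cusps}]
The differential on $Y$ attached to $f$ corresponds to the cusp form $F(\tau)=f(\tau/N)$ for $\Gamma(N)$. Let $\mu$ be the image on $X(1)$ of its probability measure. Let $E(\tau,s)=y^s+\cdots$ be the Eisenstein series for $\SL_2(\ZZ)$, and define $R(s):=\int E(\tau,s)\,\mu$. The function $R$ has residue $3/\pi$ at $s=1$. By Lemma~\ref{L:theta H} and (\ref{E:log j}),
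\[
\Theta_{e_f}\cdot\cH\le20\,R(1+\delta).
\]

Set $A_n:=\sum_\gamma|a_n(F|\gamma)|^2$, where $\gamma$ runs over $\SL_2(\ZZ/N\ZZ)$ and $a_n$ is the coefficient of $e^{2\pi in\tau/N}$. Unfolding shows that $R(s)$ is a constant multiple of $\Gamma(s+1)(N/4\pi)^s\sum_nA_nn^{-s-1}$.

Let $n$ be prime to $N$. The Hecke operator $T_n$ for $\Gamma(N)$ satisfies
\[
(F|\gamma)|T_n=(F|T_n)|\gamma'=a_n(F)\,F|\gamma',
\]
where $\gamma'=\operatorname{diag}(1,n)^{-1}\gamma\operatorname{diag}(1,n)$. Comparing coefficients and summing over $\gamma$ gives $A_{mn}=a_n(F)^2A_m$ for all $m$ dividing a power of $N$. So $R(s)$ is a constant multiple of
\[
\Gamma(s+1)(N/4\pi)^s\,S(s)\,U(s)\,L(s)\,\zeta(s),
\]
where
\[
S(s)=\sum_{m\mid N^\infty}A_mm^{-s-1}\qquad\text{and}\qquad U(s)=\zeta(2s)^{-1}\prod_{\ell\mid N}(1+\ell^{-s})^{-1}L_\ell(s)^{-1}.
\]
For real $s>1$, the function $S$ is non-increasing and $|U'/U|\le2$. We compare $R(1+\delta)$ with the residue of $R$ at $1$ and use Lemma~\ref{L:GHL}. This gives
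\[
R(1+\delta)\le\tfrac3\pi\,\Gamma(2+\delta)\,N^\delta\cdot4e^{5\delta}\,(1+\delta^{-1})\le130\Lambda.\qedhere
\]
\end{proof}

\section{Divisors on a product of curves}\label{S:product}

For a $\QQ$-divisor $D$ on $X\times Y$, let $a(D)$ and $b(D)$ be its degrees on the fibers $X\times\{y\}$ and $\{x\}\times Y$, respectively.

\subsection{Dyson's lemma}
Fix positive rational numbers $m_1$ and $m_2$. Let $\sum c_{ik}\xi^i\eta^k$ be a local equation for an effective divisor at a point, where $\xi$ and $\eta$ are local parameters on $X$ and $Y$. The \textsf{index} of the divisor at this point is $\min\{i/m_1+k/m_2:c_{ik}\ne0\}$. It is additive, and so extends to effective $\QQ$-divisors.

Two curve germs with indices $\tau$ and $\tau'$ have intersection multiplicity at least $m_1m_2\tau\tau'$. This follows from the case $m_1=m_2$ by substituting suitable powers for $\xi$ and $\eta$. The following is a variant of Vojta's form of Dyson's lemma \cite{Voj89}.

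\begin{lemma}\label{L:dyson}
Let $z_1,\dots,z_s$ be points of $X\times Y$ with distinct first coordinates and distinct second coordinates. Let $D$ be an effective $\QQ$-divisor with $a(D)\ge m_1$ and $b(D)\ge m_2$ that has index at least $1$ at each $z_i$. Then
\[
D^2\ge\tfrac34\,s\,m_1m_2-(2g_Y+s)\,a(D)^2.
\]
\end{lemma}
\begin{proof}
Let $C$ be an irreducible curve that is not a fiber, with index $\tau_i$ at $z_i$. Intersecting with the fiber $X\times\{y\}$ through $z_i$ shows that $\tau_im_1\le a(C)$. Differentiating local equations of $C$ in the direction of $Y$ gives a non-zero section of $\OO(C)\otimes\omega_Y$ on $C$. The derivative has index at least $\tau_i-1/m_2$ at $z_i$. So $C^2+(2g_Y-2)a(C)\ge m_1m_2\sum\tau_i(\tau_i-1/m_2)$, and hence
\begin{equation}\label{E:self}
C^2\ge m_1m_2\sum\tau_i^2-(2g_Y+s)\,a(C).
\end{equation}

Let $D'=\sum e_CC$ be the part of $D$ without fibers, and now let $\tau_i$ be the index of $D'$ at $z_i$. We use (\ref{E:self}), the bound for the intersection of distinct curves, and the inequality $\sum e_C^2a(C)\le a(D)^2$. They give
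\[
D'^2\ge m_1m_2\sum\tau_i^2-(2g_Y+s)\,a(D)^2.
\]
Let $U$ and $V$ be the total multiplicities in $D$ of the fibers $\{x\}\times Y$ and $X\times\{y\}$. A fiber contains at most one $z_i$, so $U/m_1+V/m_2\ge\sum(1-\tau_i)$. Therefore,
\[
D^2-D'^2=U\big(b(D)+b(D')\big)+V\big(a(D)+a(D')\big)\ge Um_2+Vm_1\ge m_1m_2\sum(1-\tau_i).
\]
The lemma follows since $\tau^2+1-\tau\ge3/4$.
\end{proof}

\begin{lemma}\label{L:nef}
A $\QQ$-divisor $M$ with $a(M)>0$, $b(M)>0$ and $M^2\ge2g_Y\,a(M)^2$ is nef.
\end{lemma}
\begin{proof}
Let $C$ be an irreducible curve that is not a fiber, let $\Phi=X\times\{y\}$ and set $a=a(M)$. By (\ref{E:self}) with $s=0$, the class $C+g_Y\Phi$ has non-negative square. The class $M-(M^2/2a)\Phi$ has square $0$. Both meet $\Phi$ positively, so their product is non-negative by the Hodge index theorem. Hence $M\cdot C\ge M^2/2a-g_Ya\ge0$.
\end{proof}

\subsection{Siegel's lemma}
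The bundle to which we will apply the next lemma is not known to be semipositive, so the arithmetic Hilbert--Samuel formula does not apply directly.

\begin{lemma}\label{L:siegel}
Let $\cM$ be an adelic $\QQ$-line bundle on $X\times Y$ over $\QQ$ whose underlying bundle $M$ is nef with $M^2>0$. Suppose that $\cM+\cB$ is nef, where $\cB$ is the pullback of a nef bundle $\cB_0$ of positive degree on $Y$. Let $\kappa$ be a real number with $\cM^3+3\kappa M^2>0$. Then there are an integer $r\ge1$ and a non-zero section $s$ of $rM$ with
\[
\sum_v\log\sup\|s\|_v\le r\kappa.
\]
\end{lemma}
\begin{proof}
The hypothesis is a strict inequality. So by approximation we may assume that $\cA:=\cM+\cB$ and $\cB_0$ are nef Hermitian $\QQ$-line bundles on integral models, and that the projection to $Y$ extends to these models. For $c\in\RR$, let $\cL(c)$ be $\cL$ with its archimedean metric multiplied by $e^{-c}$. Let $\vol$ denote the arithmetic volume. We use two results.
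\begin{itemize}
\item Yuan's inequality \cite{Yua08}: $\vol(\cN-\cN')\ge\cN^3-3\,\cN^2\cN'$ for nef $\cN$ and $\cN'$.
\item Fujita approximation \cite{Yua09,Che10}: if $\vol\cL>0$, then on birational models we can write $\cL=\cN+\cE$ with $\cN$ nef, $\cE$ effective and $\cN^3$ arbitrarily close to $\vol\cL$.
\end{itemize}

Set $\cL_u:=\cA(c)-u\cB$ for $0\le u\le1$. Its underlying bundle has square at least $M^2$. We can thus fix $c\ge\kappa$ so large that $c\deg\cB_0\ge\cB_0^2$ and $\cL_u^3\ge1$ for all $u$.

Suppose that $u$ is rational with $\vol\cL_u>0$, and write $\cL_u=\cN+\cE$ as above. Let $e\ge0$ be the degree of $\cE$ on the generic fiber over $Y$. Then
\[
\cL_u^2\,\cB-\cN^2\cB=\cE\,(\cL_u+\cN)\,\cB=\cE\,(\cA+\cN)\,\cB+e\,(c\deg\cB_0-u\,\cB_0^2)\ge0.
\]
For rational $\epsilon>0$, we deduce that $\vol\cL_{u+\epsilon}\ge\vol(\cN-\epsilon\cB)\ge\cN^3-3\epsilon\,\cL_u^2\,\cB$. Passing to the limit,
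\[
\vol\cL_{u+\epsilon}\ge\vol\cL_u-3\epsilon\,\cL_u^2\,\cB.
\]
On the other hand, $\cL_{u+\epsilon}^3=\cL_u^3-3\epsilon\,\cL_u^2\,\cB+O(\epsilon^2)$ uniformly in $u$, and $\vol\cL_0=\cL_0^3$. Take $1/\epsilon$ to be a large integer. By induction, $\vol\cL_u\ge\cL_u^3-O(\epsilon)>0$ for all multiples $u\le1$ of $\epsilon$. Letting $\epsilon\to0$ gives
\[
\vol\cM(c)\ge\cL_1^3=\cM^3+3cM^2.
\]

In a normed lattice of rank $k$, the ball of radius $T\ge1$ contains at most $(3T)^k$ times as many lattice points as the unit ball. Since $M$ is nef, $h^0(rM)=r^2M^2/2+o(r^2)$. Therefore,
\[
\vol\cM(\kappa)\ge\vol\cM(c)-3(c-\kappa)M^2\ge\cM^3+3\kappa M^2>0.
\]
So some multiple of $\cM(\kappa)$ has a non-zero section of norm at most $1$ at every place.
\end{proof}

\section{Proof of Theorem~\ref{T:height}}\label{S:proof height}

Suppose that $h>N^{10}$.

\subsection{A homomorphism}
Let $\mathcal F$ be the set of $f$ with $we_f=e_f$ and $e_fQ\neq0$. Set $q:=\sum_{f\in\mathcal F}|e_fQ|^2$. We have $q\ge\Lambda/5$ by Proposition~\ref{P:CM}. For $f\in\mathcal F$, Proposition~\ref{P:rank one} and Lemma~\ref{L:heights}(ii) give
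\[
|\ang{P,\varphi_fQ}|=|\varphi_f^\dagger P|\,|e_fQ|\ge\sqrt{h/d}\;|e_fQ|.
\]
Take $t_f=\pm\sqrt{hd}\,|e_fQ|/q$ for $f\in\mathcal F$ and $t_f=0$ otherwise. With suitable signs, $t=\sum t_f\varphi_f$ satisfies $\ang{P,tQ}\ge h$, and we have $\sum t_f^2=hd/q\le5hd/\Lambda$. We scale $t$ up and then perturb it using Lemma~\ref{L:chen}. This gives an element $t=\sum t_f\varphi_f$ of $\Hom_\QQ(J_Y,J_X)\otimes\QQ$ such that, with $n:=\tr(t^\dagger t)=\sum t_f^2$,
\begin{equation}\label{E:t}
\ang{P,tQ}\ge h\qquad\text{and}\qquad5hd/\Lambda\le n\le6hd/\Lambda.
\end{equation}
It commutes with $W$ and has operator norm at most $\sqrt n$. Note that $n\le hN^2/100$.

\subsection{A line bundle}
Let $\Theta:=\Theta_1$ on $X$ and $\Theta':=\Theta_{t^\dagger t}=\sum t_f^2\,\Theta_{e_f}$ on $Y$. From now on $\cH$ is the bundle on $Y$. By Lemma~\ref{L:theta H}, Proposition~\ref{P:cusps} and (\ref{E:genus}), the intersection numbers on the two curves satisfy
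\begin{equation}\label{E:curve numbers}
\Theta^2\le N^3,\qquad\Theta'\cdot\cH\le3000\,n\Lambda,\qquad2g\,\Theta'^2\le2000\,n^2\Lambda.
\end{equation}

We use the same letters for the pullbacks to $X\times Y$. Let $\cT$ be the pullback to $X\times Y$ of the canonically metrized Poincar\'e bundle, with height function $\ang{x,ty}$. Its underlying bundle has degree $0$ on all fibers and self-intersection $-2n$. By the Faltings--Hriljac theorem in families \cite[\S6.5]{YZ}, the Deligne pairing of $\cT$ with itself is $-\Theta'$ over $Y$ and $-\Theta_{tt^\dagger}$ over $X$. For $\lambda>0$, the bundles
\[
\cN_\pm:=\lambda\Theta\pm2\cT+\lambda^{-1}\Theta'
\]
are nef, since they come from the quadratic forms $\lambda|x\pm\lambda^{-1}ty|^2$.

Set $m_1:=1/2$, and choose a rational number $m_2$ with $h/(3\Lambda)\le m_2\le h/(2\Lambda)$. Define
\[
\cM:=\tfrac14\Theta-2\cT+\beta\cH,\qquad\text{where}\quad\beta:=\frac{8n+2^{98}m_2}{g\,d_Y}.
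\]
The underlying bundle $M$ has $a(M)=g/2$ and $b(M)=\beta d_Y$, so
\begin{equation}\label{E:M2}
M^2=2\,a(M)\,b(M)-8n=2^{98}m_2.
\end{equation}
We have $2^{98}m_2\le n$. So (\ref{E:genus}) and (\ref{E:t}) give
\begin{equation}\label{E:beta}
a(M)\ge m_1,\qquad b(M)\ge m_2,\qquad\beta\le10^3h/(d\Lambda).
\end{equation}
Since $M^2\ge N^6$, the bundle $M$ is nef by Lemma~\ref{L:nef}.

\begin{lemma}\label{L:M3}
We have $\cM^3\ge-10^9h^2/\Lambda$.
\end{lemma}
\begin{proof}
The products $\Theta^3$ and $\Theta^2\cT$ vanish, as do all those containing $\cH^2$. Also $\Theta^2\cH\ge0$. So
\[
-\cM^3\le-12\beta\,\cH\cT^2-3\,\Theta\cT^2+3\beta\,\Theta\cH\cT+8\,\cT^3.
\]
The first term equals $12\beta\,(\Theta'\cdot\cH)$. By (\ref{E:t}), (\ref{E:curve numbers}) and (\ref{E:beta}), it is at most $3\cdot10^8h^2/\Lambda$. We show that each of the other three terms is at most $h^2/\Lambda$.

Since $n\Theta-\Theta_{tt^\dagger}$ is nef, the second term is $3\,\Theta\cdot\Theta_{tt^\dagger}\le3nN^3\le hN^5$.

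Now take $\lambda=n^{1/2}N^{-3/2}$. From $\cN_-\Theta\cH\ge0$ we get
\[
2\,\Theta\cH\cT\le\lambda d_Y\,\Theta^2+2g\lambda^{-1}(\Theta'\cdot\cH)\le600\Lambda\,n^{1/2}N^{7/2}.
\]
So the third term is at most $10^5N^{5/2}h^{3/2}$.

For the last term, set
\[
U:=\lambda\,\Theta^2\Theta'+\lambda^{-1}\Theta\,\Theta'^2\le2n\lambda N^3+2000\lambda^{-1}n^2\Lambda\le2001\Lambda\,(nN)^{3/2}.
\]
From $\cN_+\Theta\Theta'\ge0$ we get $-2\,\Theta\Theta'\cT\le U$. The numbers $\Theta\cT^2$ and $\Theta'\cT^2$ are non-positive, so
\[
0\le\cN_-^3\le3U-12\,\Theta\Theta'\cT-8\,\cT^3\le9U-8\,\cT^3.
\]
Hence $8\,\cT^3\le20\Lambda N^{9/2}h^{3/2}$.

All three bounds are less than $h^2/\Lambda$, because $h>N^{10}$ and $N>10^{400}$.
\end{proof}

\subsection{A small section}
Set $\kappa:=h/4$. By (\ref{E:M2}), we have $3\kappa M^2\ge2^{96}h^2/\Lambda$. So $\cM^3+3\kappa M^2>0$ by Lemma~\ref{L:M3}. The bundle $\cM+4\Theta'$ is nef, since it equals $\cN_-+\beta\cH$ with $\lambda=1/4$. Lemma~\ref{L:siegel} thus gives a non-zero section $s$ of some $rM$ with $\sum_v\log\sup\|s\|_v\le rh/4$. Define $D:=\frac1r\operatorname{div}(s)$.

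\begin{lemma}\label{L:index}
For every $\gamma\in W$, the divisor $D$ has index at least $1$ at $z=(\gamma P,\gamma Q)$.
\end{lemma}
\begin{proof}
The element $\gamma$ acts by isometries and commutes with $t$. By Lemma~\ref{L:heights}(ii) and (\ref{E:t}),
\[
h_\cM(z)=\tfrac14|P|^2-2\ang{P,tQ}+\beta\,h(j_0)\le-\tfrac32h+13\beta.
\]

Consider the polydisc $\Delta_{\gamma P,v}\times\Delta_{\gamma Q,v}$ with coordinates $\xi=j-j_E$ and $\eta=j-j_0$. If $v$ is finite, the metric of $\cM$ is trivial on it. This follows from (\ref{E:trivial}), since $|j|_v$ is constant on $\Delta_{\gamma Q,v}$.

Suppose that $v$ is infinite. Let $u_1$ and $u_2$ be the abelian integrals on the two discs, taken from their centers. In a suitable trivialization, the function $-\log\|1\|$ for $\cM$ is
\[
\tfrac\pi4\|u_1\|^2-2\pi\re\ang{u_1,tu_2}+\beta\log^+|j_0+\eta|.
\]
The density bound in the proof of Lemma~\ref{L:heights} gives $\pi\|u_i\|^2\le1$. So this function differs from its value at $z$ by at most $\theta:=1+2\sqrt n+\beta$.

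Let $\xi^i\eta^k$ be a monomial occurring in the expansion of $s$ at $z$ for which $i/m_1+k/m_2$ is minimal. Its coefficient is a well-defined non-zero element $s_0$ of the fiber of $rM$ at $z$. Cauchy's inequality bounds $\|s_0\|_v$ at each place. Summing over the places gives
\[
-r\,h_\cM(z)=\sum_vn_v\log\|s_0\|_v\le rh/4+r\theta+i\,c(\gamma P)+k\,c(\gamma Q).
\]
We have $\theta+13\beta\le h/4$ by (\ref{E:t}) and (\ref{E:beta}). So Lemma~\ref{L:heights} yields $rh\le2hi+2\Lambda k$. By our choice of $m_1$ and $m_2$, this implies that $i/m_1+k/m_2\ge r$.
\end{proof}

The $2^{100}$ points $(\gamma P,\gamma Q)$ have distinct first coordinates and distinct second coordinates. By (\ref{E:beta}) and Lemma~\ref{L:index}, we may apply Lemma~\ref{L:dyson} to $D$. With (\ref{E:genus}) and (\ref{E:M2}), we obtain
\[
2^{98}m_2=D^2\ge\tfrac34\cdot2^{100}\cdot\tfrac12\,m_2-N^6.
\]
So $2^{97}m_2\le N^6$, which contradicts $m_2\ge h/(3\Lambda)>N^{10}/(3\Lambda)$. This completes the proof of Theorem~\ref{T:height}.

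\section{Proof of Theorem~\ref{T:main}}\label{S:proof main}

We use the following case of an isogeny estimate of Le Fourn \cite[Theorem 5.2]{LF16}, which rests on the period theorem of Gaudron and R\'emond. Let $E/\QQ$ be a non-CM elliptic curve with stable Faltings height $h_F$. If $\ell_1,\dots,\ell_m$ are distinct primes for which the image of $\rho_{E,\ell_i}$ lies in the normalizer of a Cartan subgroup, then
\begin{equation}\label{E:isogeny}
\prod_{i=1}^m\frac{\ell_i}2\le10^{7/2}\big(\max\{h_F,985\}+4m\log2\big).
\end{equation}

Suppose that $E$ has $1100$ exceptional primes $\ell_1<\dots<\ell_{1100}$ that are larger than $10^4$ and congruent to $1$ modulo $4$. The images lie in normalizers of non-split Cartan subgroups, so (\ref{E:isogeny}) applies. Set $N:=\ell_1\cdots\ell_{100}$. By Theorem~\ref{T:height}, we have $h_F\le h(j_E)/12+1\le N^{10}$. So the right side of (\ref{E:isogeny}) is at most $10^4N^{10}$. Since $\ell_i/2\ge\ell_i^{0.92}$, the left side is at least $N^{11\cdot0.92}=N^{10.12}$. This is impossible because $N>10^{400}$.

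There are $609$ primes $\ell\equiv1\pmod4$ below $10^4$. So $E$ has at most $609+1099<2000$ exceptional primes that are congruent to $1$ modulo $4$.

\end{document}
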